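\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Swan}{Swan}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

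\title{Multilinear forms with trace functions in the Burgess range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a trace function modulo a prime $q$. We prove a power saving for sums of $K(m/n)$
over integers $m,n$ of size $q^{1/4+\epsilon}$, weighted by arbitrary bounded functions of any
fixed number of linear forms in $m$ and $n$. The only irreducible trace functions that we exclude
are those for which the estimate is false. It follows that mixed character sums of binary forms,
over a box at the origin, cancel from side length $q^{1/4+\epsilon}$, where $q^{1/3+\epsilon}$ was
needed before. We also obtain a Sato--Tate law for Kloosterman sums along arithmetic progressions
of small primes.

The proof shifts each lattice point by multiples of a linear form in its own coordinates.
The shifts then act on $m/n$ by M\"obius transformations, and every complete sum that arises is a
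sum in one variable.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{s:intro}
This paper is about cancellation in short sums of a trace function against several arbitrary
sequences at once. Let $q$ be a prime, let $K$ be a trace function on $\PP^1(\F_q)$, and let
$L_1,\dots,L_r$ be linear forms in two variables with integer coefficients. The sum to be estimated is
\begin{equation}\label{e:S_prel}
\sum_{m,n} K(m/n)\,\alpha_1(L_1(m,n))\cdots\alpha_r(L_r(m,n)),
\end{equation}
where the sequences $\alpha_i$ are bounded and supported in $[-M,M]$, and nothing else is assumed
about them. For $r=2$ this is a bilinear form. For $r=3$ it includes the shifted convolution sums
\begin{equation}\label{e:trilinear}
\sum_{n}\gamma(n)\sum_m \alpha(m)\beta(m+n)K(m/n).
\end{equation}
Sums like \eqref{e:trilinear}, with a hypergeometric sum for $K$, occur as off-diagonal terms in
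moment formulas for twisted $L$-functions, see \cite{Byk96}. Completing the sum gives nothing
unless $M>q^{1/2}$. Theorem~\ref{thm:main} gives a power saving for $M\geq q^{1/4+\epsilon}$ and
every $r$.

The argument runs as follows. Write $y=(m,n)$. We first insert into \eqref{e:S_prel} the number of
pairs $(u,D)$, with $u$ a short integer vector and $D$ a small prime, such that $D$ divides
$u\cdot y$. By Lemma~\ref{lem:variance} this number is nearly constant. Next, for any $b\in\Z^2$
with $1+u\cdot b=D$, the points $y$ with $D\mid u\cdot y$ are exactly the points
\begin{equation}\label{e:shift}
y=x+(u\cdot x)b,\qquad x\in\Z^2.
\end{equation}
We let $b$ run over a box whose edges are parallel to the lines $L_i=0$. Then $r$ applications of
the Cauchy--Schwarz inequality remove all the $\alpha_i$; this is Proposition~\ref{prop:formula}.
As \eqref{e:shift} is linear in $x$, what is left depends only on the image of $x$ in
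$\PP^1(\F_q)$. These images are more than $q^{1/2}$ in number, which is enough for H\"older's
inequality to reduce the problem to complete sums in one variable. We bound those in
Proposition~\ref{prop:moment}, using Deligne's theorem.

For $r=2$, bounds for general trace functions in the P\'olya--Vinogradov range are due to Fouvry,
Kowalski and Michel \cite{FKM14}. Kowalski, Michel and Sawin \cite{KMS17} went below that range
for hyper-Kloosterman sums. The latest general result known to us is that of Fouvry, Kowalski,
Michel and Sawin \cite{FKMS25}, which treats two variables of size $q^{3/8+\epsilon}$ under
hypotheses on the monodromy group. For $r\geq3$ and a general $K$ we know of no earlier bound with
$M\leq q^{1/2}$. For complete sums, the related question of Gowers norms was studied in \cite{FKM13}.

\begin{remark}
Most of the tools are classical. Shifting by products and then applying H\"older's inequality is
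the method of Burgess \cite{Bur62}, which Friedlander and Iwaniec \cite{FI85} carried over to
Kloosterman sums. Lemma~\ref{lem:variance} is a two-dimensional form of Tur\'an's variance
argument, used here much as K\'atai uses it in \cite{Kat86}. Integer matrices of small determinant
act on trace functions in \cite{FKM15a}, and \S\ref{s:products} follows the general pattern of
\cite{FKM15b}. What we add is the substitution \eqref{e:shift}. If the step of the shift were an
independent variable, as it usually is, the complete sums would have two variables and the method
would stop at $M=q^{1/3}$.
\end{remark}

\begin{remark}
The method has clear limits. It uses the homogeneity of $K(m/n)$, so it applies only to boxes near
the origin, and it says nothing about a single sum $\sum_{m\leq M}K(m)$. The saving is a very
small power of $q$, and we have not tried to optimize it.
\end{remark}

\subsection{Preliminaries}\label{ss:notation}
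Fix a prime $\lambda\neq q$ and an isomorphism $\overline{\Q}_\lambda\cong\C$. Throughout, $\cF$ is
a middle-extension $\overline{\Q}_\lambda$-sheaf on $\PP^1$ over $\F_q$ which, on the open set
where it is lisse, is geometrically irreducible and pointwise pure of weight $0$. Let
$\Sigma\subset\PP^1(\overline{\F}_q)$ be the set of points at which $\cF$ is ramified. The
conductor of $\cF$ is
\begin{equation}
c(\cF)=\rank\cF+|\Sigma|+\sum_{\sigma\in\Sigma}\Swan_\sigma(\cF).
\end{equation}
For $t\in\PP^1(\F_q)$ let $K(t)$ be the trace of Frobenius on the stalk at $t$. By \cite{Del80} we
have $|K(t)|\leq\rank\cF$. For $y=(y_1,y_2)\in\Z^2$ we put $K[y]=K(y_1:y_2)$ if
$y\not\equiv0\bmod q$, and $K[y]=0$ otherwise.

We use Deligne's theorem \cite[Theorem~3.3.1]{Del80}, together with the Grothendieck--Lefschetz
and Euler--Poincar\'e formulas \cite[Chapter~2]{Kat88}, in the following form. Let $\cH$ be lisse
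and pure of weight $0$ on a dense open subset $V$ of $\A^1$ over $\F_q$. If the geometric
fundamental group of $V$ has no non-zero coinvariants on $\cH$, then
\begin{equation}\label{e:deligne}
\sum_{s\in V(\F_q)}\operatorname{tr}(\mathrm{Frob}_s\mid\cH)\ll q^{1/2}.
\end{equation}
The implied constant depends only on the rank of $\cH$, on its Swan conductors, and on the number
of geometric points outside $V$.

We write $e(x)=e^{2\pi ix}$.

\subsection{Multilinear forms}\label{ss:results}
Let $r\geq2$, and let $L_1,\dots,L_r$ be non-zero, pairwise non-proportional linear forms on $\Z^2$
with integer coefficients. Choose primitive vectors $v_i=(v_{i,1},v_{i,2})\in\Z^2$ with
$L_i(v_i)=0$, and let $[v_i]$ be their images in $\PP^1(\F_q)$. We call $\cF$ \emph{exceptional}
for $L_1,\dots,L_r$ if it has rank one, is everywhere tame, and
$\Sigma\subset\{[v_1],\dots,[v_r]\}$.

Let $\alpha_1,\dots,\alpha_r:\Z\to\C$ be supported in $[-M,M]$, with $|\alpha_i|\leq1$. Define
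\begin{equation}\label{e:S_def}
\Phi(y)=K[y]\prod_{i=1}^r\alpha_i(L_i(y)),\qquad S=\sum_{y\in\Z^2}\Phi(y).
\end{equation}
The trivial bound is $S\ll M^2$.

\begin{theorem}\label{thm:main}
Let $0<\epsilon\leq1/20$ and $c\geq1$. Suppose that $c(\cF)\leq c$ and that $\cF$ is not
exceptional for $L_1,\dots,L_r$. Then for $q^{1/4+\epsilon}\leq M\leq q$ we have
\begin{equation}\label{e:main}
S\ll M^2q^{-\delta},\qquad \delta=2^{-r-5}\epsilon^2.
\end{equation}
The implied constant depends only on $\epsilon$, $c$ and the forms $L_i$.
\end{theorem}

\begin{remark}
The exceptional sheaves have to be excluded. For large $q$ such a sheaf is geometrically a product
of Kummer sheaves. Off the lines $L_i\equiv0$, the function $K[y]$ is then a constant multiple of
$\prod_i\chi_i(L_i(y))$ for some Dirichlet characters $\chi_i$, and the choice
$\alpha_i=\overline{\chi_i}$ on $[-M,M]$ gives $|S|\gg M^2$.

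The exponent $1/4$ cannot be lowered without going beyond the range of Burgess. Indeed the choice
$K[y]=\chi((y_1+y_2)/y_2)$, with $\alpha_1=1$ and $\alpha_2=\chi$ on $[1,M]$, turns $S$ into the
smoothed character sum $\sum_{1\leq m,n\leq M}\chi(m+n)$.
\end{remark}

A polynomial in two variables is a sum of polynomials in linear forms. For this reason
Theorem~\ref{thm:main} contains the following estimate for mixed character sums.

\begin{corollary}\label{cor:mixed}
Let $\chi$ be a character modulo $q$ of order $\Delta\geq2$. Let $F\in\F_q[X,Y]$ be a non-zero form
of degree $d$, and suppose that $F(t,1)$ has a non-zero root in $\overline{\F}_q$ whose
multiplicity is not divisible by $\Delta$. Let $P\in\R[X,Y]$ have degree at most $g$. Then for
$0<\epsilon\leq1/20$ and $q^{1/4+\epsilon}\leq M\leq q^{1/2}$,
\begin{equation}
\sum_{1\leq m,n\leq M}\chi(F(m,n))\,e(P(m,n))\ll_{\epsilon,d,g}M^2q^{-2^{-g-8}\epsilon^2}.
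\end{equation}
\end{corollary}

We prove this in \S\ref{s:mixed}. When $P=0$, the exponent $1/4$ was reached for binary quadratic
forms by Chang \cite{Cha09}, and for products of independent linear forms by Bourgain and Chang
\cite{BC10}. Forms of arbitrary degree were treated by Pierce and Xu \cite{PX20}, and with a
polynomial phase by Pierce \cite{Pie21}. In two variables these last two results require
$M>q^{1/3+\epsilon}$. Unlike Corollary~\ref{cor:mixed}, they allow the box to lie anywhere.

For the second consequence, define angles $\theta(t;q)\in[0,\pi]$, for $t\in\F_q^\times$, by
\begin{equation}
\sum_{x\in\F_q^\times}e\left(\frac{tx+\overline{x}}{q}\right)=2\sqrt q\cos\theta(t;q).
\end{equation}
Let $\mathcal{A}_r(M)$ be the set of $r$-tuples $(p_1,\dots,p_r)$ of primes not exceeding $M$ that
are in arithmetic progression.

\begin{corollary}\label{cor:kloosterman}
Fix $r\geq3$ and $\epsilon>0$. For each prime $q$ choose $a\in\F_q^\times$ and $M$ with
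$q^{1/4+\epsilon}\leq M<q$. As $q\to\infty$, the angles
\begin{equation}
\theta(ap_1\overline{p_2};q),\qquad(p_1,\dots,p_r)\in\mathcal{A}_r(M),
\end{equation}
become equidistributed for the measure $\frac2\pi\sin^2\theta\,d\theta$.
\end{corollary}

\section{A reduction of the multilinear sum}\label{s:formula}
We keep the hypotheses of Theorem~\ref{thm:main}. From here to the end of \S\ref{s:proof}, implied
constants may depend on $\epsilon$, $c$ and the $L_i$, and $q$ is assumed large in terms of these.
Put
\begin{equation}\label{e:parameters}
B=\lfloor q^\epsilon\rfloor,\qquad \ell=\lceil1/\epsilon\rceil,\qquad E=2^r\ell,\qquad
W=\lfloor q^{\epsilon/(14E)}\rfloor.
\end{equation}
Then $W<B$ and $2B<q$. Since $\epsilon\leq1/20$, we also have $M\geq B^6$. As $L_1$ and $L_2$ are
independent, $\Phi$ is supported in a square $[-R,R]^2$, for an integer $R$ with $M\leq R\ll M$.
The points $[v_i]$ are distinct because $q$ is large.

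\subsection{Averaging over divisibility conditions}
Let $\cP$ be the set of primes in $(B,2B]$. Let $\cU$ be the set of vectors $u=(1,w)$, with
$1\leq w\leq W$, such that the form $u\cdot y$ does not vanish modulo $q$ at any point of
$\Sigma\cup\{[v_1],\dots,[v_r]\}$. Each of these points rules out at most one $w$, so
$|\cU|=W+O(1)$. Define
\begin{equation}
n(y)=\#\{(u,D)\in\cU\times\cP: D\mid u\cdot y\},\qquad \mu=|\cU|\sum_{D\in\cP}\frac1D.
\end{equation}
By Chebyshev's estimates, $\mu\asymp W/\log B$.

\begin{lemma}\label{lem:variance}
We have
\begin{equation}
\sum_{y\in\Z^2\cap[-R,R]^2}(n(y)-\mu)^2\ll\mu M^2.
\end{equation}
\end{lemma}

\begin{proof}
Write $n(y)-\mu=\sum_{u,D}\xi_{u,D}(y)$, where $\xi_{u,D}(y)=1_{D\mid u\cdot y}-1/D$. The product
$\xi_{u,D}\,\xi_{u',D'}$ is bounded by $1$ and has period $DD'\leq4B^2$ in each coordinate. Its sum
over the square is therefore $(2R+1)^2$ times its mean, plus $O(MB^2)$.

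If $D\neq D'$, the mean is zero by the Chinese remainder theorem. If $D=D'$ and $u\neq u'$, then
$0<|w-w'|<D$. So $u$ and $u'$ are independent modulo $D$, and the mean is again zero. If
$(u,D)=(u',D')$, the mean is at most $1/D$. The sum in the lemma is thus
$\ll\mu M^2+W^2B^4M$. The second term is $O(\mu M^2)$ since $W<B$ and $M\geq B^6$.
\end{proof}

By Lemma~\ref{lem:variance} and the Cauchy--Schwarz inequality,
$\mu S=\sum_yn(y)\Phi(y)+O(\mu^{1/2}M^2)$. We expand $n(y)$. The terms with $u\cdot y=0$ contribute
$O(WBM)$, which is smaller than the error already present. Hence
\begin{equation}\label{e:S_Su}
S=\frac1\mu\sum_{u\in\cU}S_u+O(\mu^{-1/2}M^2),\qquad
S_u=\sum_{D\in\cP}\ \sum_{\substack{y\in\Z^2\\ D\mid u\cdot y\neq0}}\Phi(y).
\end{equation}

\subsection{Removing the coefficients}\label{ss:removing}
Fix $u=(1,w)\in\cU$, and use $z=y_2/(u\cdot y)$ as a coordinate on $\PP^1$. Let $\cG$ be the sheaf
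$\cF$ in this coordinate, and let $G$ be its trace function. Thus
\begin{equation}
K[y]=G\left(\frac{y_2}{u\cdot y}\right)\qquad\text{when } q\nmid u\cdot y.
\end{equation}
By the definition of $\cU$ we may regard $\Sigma$ as a subset of $\overline{\F}_q$. The integers
$c_i=u\cdot v_i$ are prime to $q$, and the points $[v_i]$ become distinct elements
$z_i=v_{i,2}/c_i$ of $\F_q$.

For $k\in\Z$ and $h=(h_1,\dots,h_r)\in\{1,\dots,B\}^r$, put
\begin{equation}\label{e:bD}
b(h)=(k,0)+\sum_{i=1}^rh_iv_i,\qquad D(h)=1+u\cdot b(h)=1+k+\sum_{i=1}^rc_ih_i.
\end{equation}
We suppress $k$ in the notation, and write $b_2(h)$ for the second coordinate of $b(h)$. When
$D(h)\in\cP$, it is invertible modulo $q$, and we define
\begin{equation}
\varphi_h(s)=\frac{s+b_2(h)}{D(h)},\qquad f_s(h)=G(\varphi_h(s))\qquad(s\in\F_q).
\end{equation}
When $D(h)\notin\cP$ we set $f_s(h)=0$.

Given $h^0,h^1\in\{1,\dots,B\}^r$ and $\omega\in\{0,1\}^r$, write
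$h^\omega=(h_1^{\omega_1},\dots,h_r^{\omega_r})$ and $|\omega|=\sum_i\omega_i$. Let $\cC$ denote
complex conjugation. We define
\begin{equation}\label{e:Q}
Q_{u,k}(s)=B^{-2r}\sum_{h^0,h^1}\ \prod_{\omega\in\{0,1\}^r}\cC^{|\omega|}f_s(h^\omega).
\end{equation}
This number is real and non-negative. Suppose that $g_1,\dots,g_r$ are functions of $h$ bounded by
$1$, and that $g_i$ does not depend on $h_i$. Applying the Cauchy--Schwarz inequality once for each
$i$ gives the box norm inequality (see \cite[Appendix~B]{GT10})
\begin{equation}\label{e:box}
\Big|B^{-r}\sum_hf_s(h)\prod_{i=1}^rg_i(h)\Big|^{2^r}\leq Q_{u,k}(s).
\end{equation}

\begin{proposition}\label{prop:formula}
There are numbers $A\asymp WM/B$, $X\asymp WM$ and $H\asymp WB$, with $1\leq A<q$, such that
\begin{equation}\label{e:Su}
|S_u|\leq\sum_{|k|\leq H}\ \sum_{s\in\F_q}\nu(s)\,Q_{u,k}(s)^{1/2^r}.
\end{equation}
Here
\begin{equation}
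\nu(s)=\#\{(a,x_2)\in\Z^2: 1\leq|a|\leq A,\ |x_2|\leq X,\ x_2\equiv as\bmod q\}.
\end{equation}
\end{proposition}

\begin{proof}
Let $b\in\Z^2$, and suppose that $D=1+u\cdot b\neq0$. If $y=x+(u\cdot x)b$, then
$u\cdot y=D\,(u\cdot x)$. Conversely, if $u\cdot y=aD$ with $a\in\Z$, then $x=y-ab$ satisfies
$u\cdot x=a$. So \eqref{e:shift} is a bijection from $\Z^2$ onto $\{y:D\mid u\cdot y\}$.

For each $h$, the map $k\mapsto D(h)$ is a bijection of $\Z$. We apply the substitution with
$b=b(h)$ and average over $h$. This gives the exact formula
\begin{equation}\label{e:exact}
S_u=\sum_{k\in\Z}\ \sum_{\substack{x\in\Z^2\\ a=u\cdot x\neq0}}
B^{-r}\sum_{h:\,D(h)\in\cP}\Phi(x+ab(h)).
\end{equation}
The point $x$ is determined by the pair $(a,x_2)$. Consider a non-zero term, and let $y=x+ab(h)$.
From $B<D(h)\leq2B$ and $c_i\ll W$ we get $k\ll WB$. From $y\in[-R,R]^2$ we get
\begin{equation}
|a|=\frac{|u\cdot y|}{D(h)}\leq\frac{2WR}{B},\qquad |x_2|=|y_2-ab_2(h)|\ll WM.
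\end{equation}
We take $A=2WR/B$, and choose $H$ and $X$ according to the other two bounds. Since $M\leq q$,
\eqref{e:parameters} shows that $A<q$.

Now fix $k$, $a$ and $x_2$ in these ranges, and put $s=x_2\overline a\in\F_q$. Then
\begin{equation}
K[x+ab(h)]=G\left(\frac{x_2+ab_2(h)}{aD(h)}\right)=f_s(h).
\end{equation}
The function $g_i(h)=\alpha_i(L_i(x+ab(h)))$ does not depend on $h_i$, because $L_i(v_i)=0$.
Applying \eqref{e:box} to the average over $h$ in \eqref{e:exact} gives \eqref{e:Su}.
\end{proof}

\section{Sums of products of affine transforms of a trace function}\label{s:products}
In this section $u\in\cU$ and $k\in\Z$ are fixed, and all estimates are uniform in them. We prove
the following bound for a high moment of $Q_{u,k}$.

\begin{proposition}\label{prop:moment}
We have
\begin{equation}
\sum_{s\in\F_q}Q_{u,k}(s)^{2\ell}\ll q^{1/2}.
\end{equation}
\end{proposition}

\subsection{Cubes and their singular points}
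By a \emph{cube} we mean a pair $(h^0,h^1)$, as in \eqref{e:Q}, such that $D(h^\omega)\in\cP$ for
all $\omega$. Only cubes contribute to \eqref{e:Q}. The sheaf $\varphi_h^*\cG$ is ramified exactly
at the points
\begin{equation}\label{e:pz}
p_z(h)=D(h)z-b_2(h)=(1+k)z+\sum_{i=1}^rc_i(z-z_i)h_i,\qquad z\in\Sigma.
\end{equation}
The coefficient of $h_i$ here vanishes if and only if $z=z_i$. Let $\mathbf e_i\in\{0,1\}^r$ be the
$i$th unit vector. Then $p_{z_i}(h^0)=p_{z_i}(h^{\mathbf e_i})$ for every cube.

We call a cube \emph{regular} if the following two conditions hold in $\overline{\F}_q$:
\begin{enumerate}
\item for $z,z'\in\Sigma$ and $\omega\neq0$ we have $p_z(h^0)\neq p_{z'}(h^\omega)$, except when
$z=z'=z_i$ and $\omega=\mathbf e_i$ for some $i$;
\item for each $i$, the ratio $D(h^{\mathbf e_i})/D(h^0)$ has order greater than $c^2$ in
$\F_q^\times$.
\end{enumerate}
We say that a cube $(h^0,h^1)$ \emph{meets} a cube $(\tilde h^0,\tilde h^1)$ if
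$p_z(h^0)=p_{z'}(\tilde h^\omega)$ for some $z,z'\in\Sigma$ and some $\omega$. A $2\ell$-tuple of
cubes is \emph{good} if one of its entries is regular and meets none of the other $2\ell-1$ entries.

\begin{lemma}\label{lem:count}
The number of $2\ell$-tuples of cubes that are not good is $O(B^{4r\ell-2\ell/3})$.
\end{lemma}

\begin{proof}
Since $B<q$, a non-constant affine equation over $\overline{\F}_q$ in the $2r$ coordinates of
$(h^0,h^1)$ has at most $B^{2r-1}$ solutions.

We first count the cubes that are not regular. In the equation $p_z(h^0)=p_{z'}(h^\omega)$, the
variable $h_i^1$ occurs with coefficient $c_i(z'-z_i)$ whenever $\omega_i=1$. For $\omega\neq0$ the
equation is therefore non-constant, unless $\omega=\mathbf e_i$ and $z'=z_i$. In that case it reads
$D(h^0)(z-z_i)=0$, which forces $z=z_i$. If (2) fails, then $D(h^{\mathbf e_i})=\zeta D(h^0)$ for
one of $O(1)$ roots of unity $\zeta$, and here $h^1_i$ has coefficient $c_i\neq0$. So $O(B^{2r-1})$
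cubes are not regular.

Similarly, $O(B^{2r-1})$ cubes meet a given cube. Indeed $r\geq2$, so every $z$ differs from some
$z_i$, and $p_z(h^0)$ is non-constant by \eqref{e:pz}.

Now take a tuple that is not good. For each index $j$, either the $j$th cube is not regular, or we
can choose an index $\kappa(j)\neq j$ such that the $j$th cube meets the $\kappa(j)$th. There are
$O(1)$ such patterns, and we fix one. In the graph with edges $\{j,\kappa(j)\}$, no subgraph has
more edges than vertices. So every subgraph has a vertex of degree at most $2$, and the graph can be
coloured with three colours. It follows that there is a set $J$ of at least $2\ell/3$ indices that
contains no edge. Once the cubes with indices outside $J$ are chosen, each cube with index in $J$
can be chosen in $O(B^{2r-1})$ ways.
\end{proof}

\subsection{Monodromy}
To a $2\ell$-tuple of cubes we attach the sheaf
\begin{equation}\label{e:H}
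\cH=\bigotimes_{(h^0,h^1)}\ \bigotimes_{\omega\in\{0,1\}^r}\varphi_{h^\omega}^*\cG^{(\omega)}.
\end{equation}
The first product is over the entries of the tuple. The sheaf $\cG^{(\omega)}$ is $\cG$ for even
$|\omega|$ and the dual of $\cG$ for odd $|\omega|$. We consider $\cH$ on the open set
$V\subset\A^1$ where all the factors are lisse, and write $\Pi$ for the geometric fundamental group
of $V$.

\begin{lemma}\label{lem:monodromy}
If the tuple is good, then $\Pi$ has no non-zero coinvariants on $\cH$.
\end{lemma}

\begin{proof}
Each factor of \eqref{e:H} is an irreducible representation of $\Pi$. In characteristic zero their
tensor product is semisimple, so it is enough to show that it has no non-zero invariants.

Let $\Gamma$ be the image of the geometric fundamental group in the representation given by $\cG$.
For $z\in\Sigma$, let $\Gamma_z\neq1$ be the closed normal subgroup of $\Gamma$ generated by the
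inertia at $z$. Since $\PP^1$ is simply connected, the $\Gamma_z$ generate $\Gamma$ topologically.

Let $(h^0,h^1)$ be a regular entry of the tuple that meets no other entry. Let $\rho$ and $\rho_i$
be the representations of $\Pi$ given by $\varphi_{h^0}^*\cG$ and
$\varphi_{h^{\mathbf e_i}}^*\cG$. Thus $\rho$ and the duals $\rho_i^\vee$ are factors of
\eqref{e:H}. For $z\in\Sigma$, let $N_z$ be the closed normal subgroup of $\Pi$ generated by the
inertia at $p_z(h^0)$. Then $\rho(N_z)=\Gamma_z$. By the choice of the cube, $N_z$ acts trivially
on every factor of \eqref{e:H} other than $\rho$ and, when $z=z_i$, the factor $\rho_i^\vee$.

Suppose that a normal subgroup $N$ of $\Pi$ acts non-trivially on $\rho$ and trivially on all the
other factors. The $N$-invariants of $\rho$ form a proper subrepresentation, so they are zero. Then
$\cH$ has no $N$-invariants, and we are done. If some $z\in\Sigma$ is not one of the $z_i$, we can
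take $N=N_z$. If $z_i,z_j\in\Sigma$ are distinct and $\Gamma_{z_i}$ does not commute with
$\Gamma_{z_j}$, we can take $N=[N_{z_i},N_{z_j}]\subset N_{z_i}\cap N_{z_j}$.

It remains to treat the case in which $\Sigma\subset\{z_1,\dots,z_r\}$ and the groups $\Gamma_z$
for distinct $z$ commute with one another. We claim that $\cG$ is then wildly ramified somewhere.
Suppose that it is tame, and let $z\in\Sigma$. The affine line has no non-trivial connected tame
\'etale cover, so the $\Gamma_{z'}$ with $z'\neq z$ already generate $\Gamma$ topologically. Hence
$\Gamma_z$ is central. As this holds for all $z$, the group $\Gamma$ is abelian and $\cG$ has rank
one. So $\cF$ is exceptional, contrary to our hypothesis.

Let $\cG$ be wild at $z_i$. Put $N=N_{z_i}$ and $p=p_{z_i}(h^0)=p_{z_i}(h^{\mathbf e_i})$. The
restriction of $\cG$ to the normal subgroup $\Gamma_{z_i}$ is semisimple. It is also isotypic,
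because $\Gamma$ is topologically generated by $\Gamma_{z_i}$ and its centralizer, and both of these
preserve each isotypic component. So $\rho|_N$ and $\rho_i|_N$ are isotypic, and they have the same
dimension.

Assume that $\cH$ has a non-zero invariant vector. Then $\Hom_N(\rho_i,\rho)\neq0$, and therefore
$\rho|_N\cong\rho_i|_N$. In particular $\rho$ and $\rho_i$ are isomorphic on the inertia group at
$p$. Now
\begin{equation}
\varphi_{h^0}(s)-z_i=\frac{s-p}{D(h^0)},\qquad
\varphi_{h^{\mathbf e_i}}(s)-z_i=\frac{s-p}{D(h^{\mathbf e_i})}.
\end{equation}
So the inertia representation of $\cG$ at $z_i$ is isomorphic to its pullback under
$t\mapsto\zeta t$, where $t=z-z_i$ and $\zeta=D(h^{\mathbf e_i})/D(h^0)$. This pullback permutes
the isomorphism classes of the irreducible constituents. Let $\tau$ be a constituent with
$\Swan(\tau)>0$. Its class is fixed by $\zeta^a$ for some $a$ with $1\leq a\leq c$.

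Let $n$ be the order of $\zeta^a$, which is prime to $q$. The field $\overline{\F}_q((t))$ is a
cyclic extension of $\overline{\F}_q((t^n))$, with group generated by $t\mapsto\zeta^at$. An
invariant irreducible representation extends across a cyclic quotient. So $\tau$ extends to a
representation $\tau'$ of the absolute Galois group of $\overline{\F}_q((t^n))$. The field
extension is tame of degree $n$, whence $\Swan(\tau)=n\Swan(\tau')$. Swan conductors are integers,
so $n\leq\Swan(\tau)\leq c$. Thus $\zeta$ has order at most $c^2$, which contradicts condition (2).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:moment}}
Expand $Q_{u,k}(s)^{2\ell}$ using \eqref{e:Q}. We obtain $B^{-4r\ell}$ times a sum over
$2\ell$-tuples of cubes. Since $\cG$ is pure of weight $0$, its dual has trace function
$\overline G$ at the points where it is lisse. So for $s\in V(\F_q)$ the term attached to a tuple
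is the trace of Frobenius on the sheaf \eqref{e:H}. The remaining $O(1)$ values of $s$ contribute
$O(1)$.

The sheaf $\cH$ is pure of weight $0$. Its rank, its Swan conductors and the number of points
outside $V$ are bounded in terms of $c$, $r$ and $\ell$. For a good tuple, the sum over $s$ is
therefore $O(q^{1/2})$, by Lemma~\ref{lem:monodromy} and \eqref{e:deligne}. For any other tuple it
is $O(q)$. By Lemma~\ref{lem:count},
\begin{equation}
\sum_{s\in\F_q}Q_{u,k}(s)^{2\ell}\ll q^{1/2}+qB^{-2\ell/3}.
\end{equation}
Finally, \eqref{e:parameters} gives $B^{2\ell/3}\gg q^{2/3}$. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{s:proof}
With $A$ and $X$ as in Proposition~\ref{prop:formula}, put $Z=AX$. Then
\begin{equation}\label{e:Z}
Z\asymp\frac{W^2M^2}{B},\qquad q^{1/2+\epsilon}\ll Z\ll q^3.
\end{equation}

\begin{lemma}\label{lem:nu}
We have
\begin{equation}
\sum_s\nu(s)\ll Z,\qquad \sum_s\nu(s)^2\ll q^{\epsilon/2}Z\left(1+\frac Zq\right).
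\end{equation}
\end{lemma}

\begin{proof}
The first bound is clear. The second sum counts the solutions of
\begin{equation}
ax'=a'x+jq,\qquad 1\leq|a|,|a'|\leq A,\quad |x|,|x'|\leq X,
\end{equation}
in integers, and necessarily $|j|\leq2Z/q$. There are $O(Z(1+Z/q))$ triples $(a',x,j)$. If
$a'x+jq\neq0$, the divisor bound leaves $O(q^{\epsilon/2})$ choices for $(a,x')$. If $a'x+jq=0$,
then $x'=0$, and $q\mid x$ because $A<q$. There are $O(A^2(1+X/q))$ such solutions, which is
acceptable since $A\ll X$.
\end{proof}

Recall that $E=2^r\ell$. By H\"older's inequality and the Cauchy--Schwarz inequality,
\begin{equation}
\sum_s\nu(s)Q_{u,k}(s)^{1/2^r}
\leq\Big(\sum_s\nu(s)\Big)^{1-\frac1E}\Big(\sum_s\nu(s)^2\Big)^{\frac1{2E}}
\Big(\sum_sQ_{u,k}(s)^{2\ell}\Big)^{\frac1{2E}}.
\end{equation}
By Lemma~\ref{lem:nu}, Proposition~\ref{prop:moment} and \eqref{e:Z}, the right hand side is
\begin{equation}
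\ll Z\left(q^{\frac12+\frac\epsilon2}\left(\frac1Z+\frac1q\right)\right)^{\frac1{2E}}
\ll Zq^{-\frac{\epsilon}{4E}}.
\end{equation}
There are $O(WB)$ values of $k$ in \eqref{e:Su}, so
\begin{equation}
S_u\ll W^3M^2q^{-\frac{\epsilon}{4E}}.
\end{equation}
We insert this into \eqref{e:S_Su}. Using $\mu\asymp W/\log q$ and the value of $W$ in
\eqref{e:parameters}, we find that
\begin{equation}
S\ll M^2\left(W^3q^{-\frac\epsilon{4E}}+W^{-\frac12}\right)\log q
\ll M^2q^{-\frac{\epsilon}{28E}}\log q.
\end{equation}
Since $\epsilon\leq1/20$, we have $\ell\leq21/(20\epsilon)$. Hence
$\epsilon/(28E)>\epsilon^2/(30\cdot2^r)>\delta$, and \eqref{e:main} follows. \qed

\section{Proof of Corollary~\ref{cor:mixed}}\label{s:mixed}
We may assume that $q$ is large in terms of $d$ and $g$. Let $t_0\neq0$ be a root of $F(t,1)$ whose
multiplicity is not divisible by $\Delta$. Let $\cF$ be the middle extension of the Kummer sheaf
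attached to $\chi(F(t,1))$. It has rank one and conductor at most $d+2$, and it is ramified at
$t_0$. For $1\leq m,n\leq M$ we have
\begin{equation}\label{e:kummer}
\chi(F(m,n))=\chi(n)^dK(m/n),
\end{equation}
unless $m/n$ is a root of $F(t,1)$. This excludes at most $dM$ pairs.

Choose distinct integers $a_0,\dots,a_g\in\{1,\dots,g+2\}$, none of which reduces to $-t_0$. For
$j\leq g$, the powers $(X+a_iY)^j$ span the space of real forms of degree $j$, by the
non-vanishing of the Vandermonde determinant. So there are real polynomials $P_i$ such that
\begin{equation}
P(m,n)=\sum_{i=0}^gP_i(m+a_in).
\end{equation}
We use the $r=g+3$ linear forms $m$, $n$ and $m+a_in$. None of them vanishes at $(t_0:1)$, so $\cF$
is not exceptional for them. To $m$ we attach the indicator function of $[1,M]$, and to $n$ the
restriction of $\chi^d$ to $[1,M]$. To $m+a_in$ we attach the restriction of $e(P_i(\cdot))$ to
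$[1,(g+3)M]$. By \eqref{e:kummer}, the sum in the corollary is $S+O(dM)$.

Now apply Theorem~\ref{thm:main} with $(g+3)M$ in place of $M$. There are only $g+2$ possible sets
$\{a_i\}$, so the implied constant depends only on $\epsilon$, $d$ and $g$. \qed

\section{Proof of Corollary~\ref{cor:kloosterman}}\label{s:kloosterman}
We may assume that $\epsilon\leq1/20$. Put $U_j(\theta)=\sin((j+1)\theta)/\sin\theta$. By Weyl's
criterion it suffices to show that, for each fixed $j\geq1$,
\begin{equation}\label{e:weyl}
\sum_{(p_1,\dots,p_r)\in\mathcal{A}_r(M)}U_j(\theta(ap_1\overline{p_2};q))=o(|\mathcal{A}_r(M)|).
\end{equation}

The Kloosterman sheaf of rank two, normalized to have weight $0$, has trivial determinant, bounded
conductor, and trace function $-2\cos\theta(t;q)$ on $\F_q^\times$. Its geometric monodromy group
is $\SL_2$ \cite[Theorems~4.1.1 and~11.1]{Kat88}. Let $\cF$ be the middle extension of the pullback
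of its $j$th symmetric power under $t\mapsto at$. Then $\cF$ is geometrically irreducible, it has
conductor $O_j(1)$, and $K(t)=(-1)^jU_j(\theta(at;q))$ for $t\in\F_q^\times$. It has rank
$j+1\geq2$, so it is not exceptional.

Take $L_i(y)=y_1+(i-1)(y_2-y_1)$ for $1\leq i\leq r$, and let each $\alpha_i$ be the indicator
function of the primes up to $M$. The left hand side of \eqref{e:weyl} is then $(-1)^jS$, which is
$O(M^2q^{-\delta})$ by Theorem~\ref{thm:main}. On the other hand, Green and Tao \cite{GT08} proved
that $|\mathcal{A}_r(M)|\gg_rM^2(\log M)^{-r}$ for large $M$. Since $M<q$, this gives
\eqref{e:weyl}. \qed

\end{document}
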